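\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\def\ep{\varepsilon}\def\nab{\nabla}\def\nb{\nabla^\bot}\def\dt{\partial_t}
\def\io{\int_\Omega}\def\R{\mathbb{R}}\def\BB{\mathbb{B}}\def\ale{|\log\ep|}
\def\cF{\mathcal{F}}\def\cW{\mathcal{W}}\def\cT{\mathcal{T}}
\def\cJ{\mathcal{J}}\def\cH{\mathcal{H}}\def\cN{\mathcal{N}}
\DeclareMathOperator{\curl}{curl}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\supp}{supp}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{main}{Theorem}
\theoremstyle{remark}\newtheorem{remark}[lem]{Remark}

\title{Flux-flow resistivity and vortex dynamics for the Gor'kov--Eliashberg equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

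\begin{abstract}
We study the two-dimensional time-dependent Ginzburg--Landau equations with an applied current, in the physical scaling where electric fields are screened on the scale $\ep$ of a vortex core. We first show that a fixed current raises the energy by at most a constant, however long it acts. We then derive the motion law of the vortices as $\ep\to0$ and continue it through pair annihilations and exits at the boundary. The drag coefficient is finite and is determined by the core. Finally, we prove the Bardeen--Stephen law for periodic arrays of vortices: the electric field, averaged over infinite time at fixed $\ep$, is asymptotically proportional to the current, with the resistivity predicted by Schmid, Gor'kov--Kopnin and Hu--Thompson. This holds for all currents up to $\ep^{-\gamma}$, for any $\gamma<1$, and for all initial data below the energy of an additional critical vortex pair.
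\end{abstract}

\section{Introduction}

\subsection{The equations and the two geometries}

Gor'kov and Eliashberg \cite{ge} describe a current-carrying superconductor by a complex order parameter $u$, a vector potential $A$ and a scalar potential $\Phi$ satisfying
\begin{equation}\label{tdgl}
\begin{cases}
\dt u+i\Phi u=\Delta_Au+\ep^{-2}u(1-|u|^2),\\
\sigma(\dt A+\nab\Phi)=\lambda^2\nb\curl A+(iu,\nab_Au)-I.
\end{cases}
\end{equation}
Here $\nab_A=\nab-iA$, $\Delta_A=\nab_A\cdot\nab_A$, $x^\bot=(-x_2,x_1)$, and $(\cdot,\cdot)$ is the real inner product of $\mathbb C$. The electric field is $E=-(\dt A+\nab\Phi)$, the normal current is $\sigma E$, and the supercurrent is $(iu,\nab_Au)$.

The model contains three lengths: the coherence length $\ep$, the magnetic penetration depth $\lambda$, and the depth $\sqrt\sigma$ to which an electric field penetrates the superconducting phase. The microscopic derivation ties the third to the first by $\sigma=\ep^2/12$; see \cite{ht,gk}. We therefore assume throughout that
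\begin{equation}\label{scaling}
\sigma=s\ep^2\quad\text{for a fixed }s>0.
\end{equation}
We consider two ways of applying a current.
\begin{itemize}
\item[(B)] \emph{Boundary current}, as in Tice \cite{tice}. The domain $\Omega\subset\R^2$ is smooth, bounded and simply connected, $\lambda=1$, $I=0$, and
\[
\nab_Au\cdot\nu=0,\qquad \curl A=H\qquad\text{on }\partial\Omega.
\]
The function $H$ is smooth and fixed. Its tangential derivative is the current crossing the boundary.
\item[(P)] \emph{Periodic array with a transport current.} Here $\Omega$ is a fixed flat torus, $u$ is a section of a Hermitian line bundle of degree $N\ge1$, and $A$ is a connection on it. Thus $b=2\pi N/|\Omega|$ is the mean magnetic field. We take $\lambda\ge1$ and a constant vector $I$. By \eqref{tdgl}, $I$ is the mean of the total current $\sigma E+(iu,\nab_Au)$. This is the usual model for the bulk of a sample in the mixed state.
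\end{itemize}
In case (B) we set $b=0$. In case (P), conditions on $\partial\Omega$ are void. We say that the \emph{forcing is fixed} in case (B), and in case (P) if $I$ and $\lambda$ do not depend on $\ep$. Solutions are smooth, are defined for all $t\ge0$, and satisfy $|u|\le1$ (see Appendix \ref{appA}).

\subsection{Definitions and notation}

Following \cite{tice,st}, we first separate the vortices from the background supercurrent $Z$. In case (B), let
\begin{equation}\label{back}
\begin{cases}-\Delta h_0+h_0=0&\text{in }\Omega,\\ h_0=H&\text{on }\partial\Omega,\end{cases}
\qquad
\begin{cases}-\sigma\Delta\phi_\ep+\phi_\ep=0&\text{in }\Omega,\\ \sigma\partial_\nu\phi_\ep=\nb h_0\cdot\nu&\text{on }\partial\Omega,\end{cases}
\end{equation}
and put $Z_0=-\nb h_0$, $Z=Z_0+\sigma\nab\phi_\ep$ and $\alpha=1$. In case (P), put $Z_0=I$, let $Z$ be the smallest solution of $(1-\ep^2|Z|^2)Z=I$, and put $\alpha=(1-\ep^2|Z|^2)^{1/2}$. This requires $|I|$ to be below the \emph{depairing current} $2/(3\sqrt3\,\ep)$. In both cases we set $v=u/\alpha$ and $B=A+Z$. The energy and the vorticity are
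\[
F_\ep=\io\frac12|\nab_Bu|^2+\frac{(\alpha^2-|u|^2)^2}{4\ep^2}+\frac{\lambda^2}2(\curl B-b)^2,
\qquad \mu_\ep=\curl(iv,\nab_Bv)+\curl B.
\]
Vorticities are compared in the norm $\|\cdot\|_{-1}$, dual to the $C^1(\bar\Omega)$ functions that vanish on $\partial\Omega$. A \emph{vortex} of degree $d\in\mathbb Z\setminus\{0\}$ is an atom $2\pi d\delta_a$ with $a\in\Omega$. It is \emph{simple} if $d=\pm1$.

Let $G(\cdot,y)$ solve $-\Delta G+G=2\pi\delta_y$ with zero boundary values in case (B), and $-\Delta G+\lambda^{-2}G=2\pi(\delta_y-|\Omega|^{-1})$ in case (P). With $S(x,y)=G(x,y)+\log|x-y|$, the renormalized energy is
\[
W_d(a)=\pi\sum_{i\ne j}d_id_jG(a_i,a_j)+\pi\sum_id_i^2S(a_i,a_i).
\]

Let $U_\pm=f(r)e^{\pm i\theta}$ be the radial vortex solutions of $\Delta U+U(1-|U|^2)=0$ in $\R^2$. The \emph{drag coefficient} is
\begin{equation}\label{eta}
\eta=\min_{\psi\in H^1_{loc}(\R^2;\R)}\int_{\R^2}|\partial_1U_+-i\psi U_+|^2+s|\nab\psi|^2\in(0,\infty).
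\end{equation}
It is the dissipation of a vortex moving at unit speed, and the minimizer is the electric potential of that vortex. We write $\BB(x,r)$ for a disc, $\BB_R=\BB(0,R)$, and $\|\cdot\|_p$ for the norm of $L^p(\Omega)$.

\subsection{Known results and physical predictions}

A current pushes the vortices, and moving vortices generate an electric field. A clean type-II superconductor in a magnetic field is therefore not a perfect conductor. Bardeen and Stephen \cite{bs} argued that it obeys Ohm's law, with a \emph{flux-flow resistivity} $\varrho_f$ of order $\varrho_nb/H_{c2}$. Here $\varrho_n=1/\sigma$ is the normal resistivity and $H_{c2}=\ep^{-2}$ is the upper critical field. Formal expansions of \eqref{tdgl} by Schmid \cite{schmid}, Gor'kov and Kopnin \cite{gk}, and Hu and Thompson \cite{ht} led to the prediction
\begin{equation}\label{BS}
\varrho_f=\frac{2\pi b}{\eta}=\frac{2\pi s}{\eta}\,\varrho_n\,\frac{b}{H_{c2}}.
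\end{equation}
We know of no proof of this law.

Vortex motion as $\ep\to0$ was first derived rigorously without gauge fields \cite{lin,js}, and then with a magnetic field \cite{spirn,ssg}. Tice \cite{tice} introduced the boundary current and obtained the Lorentz force. Serfaty and Tice \cite{st} reached currents of order $\ale$, and Duerinckx and Serfaty \cite{ds} treated many vortices in a forced model without gauge fields. Two obstacles separate these results from \eqref{BS}.

First, they either omit the electric field or keep $\sigma$ fixed. The dissipation is then spread over all scales between $\ep$ and $1$, and the drag is $\pi\ale$ whatever the core looks like. This logarithm is what the product estimate of \cite{ssp} detects. Under \eqref{scaling} it is absent. A finite drag does appear in the work of Gustafson and Sigal \cite{gs}, who fix $\ep$ and study vortices many penetration depths apart, with no current.

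Second, a resistivity is an average over infinite time at fixed $\ep$. The results with a current concern well-prepared data on bounded intervals of the vortex time scale, because the current feeds energy into the system. In \cite{tice,st} they also stop at the first collision or exit. Tice points out that his analysis cannot rule out that a vortex leaving the sample is replaced by one entering elsewhere. Without current and gauge fields, collisions were understood by Serfaty \cite{serf} and by Bethuel, Orlandi and Smets \cite{bos}.

\subsection{Main results}

Our first result says that the energy supplied by the current never accumulates.

\begin{main}[proved as Theorem \ref{energy}]\label{T1}
Suppose the forcing is fixed and $F_\ep(0)\le M\ale$. There is a constant $C$ such that, for small $\ep$,
\[
F_\ep(t_2)\le F_\ep(t_1)+C\qquad\text{for all }0\le t_1\le t_2<\infty.
\]
\end{main}

Under \eqref{scaling} the vortices move in the original time scale.

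\begin{main}[proved in Section \ref{secdyn}]\label{T2}
Under the hypotheses of Theorem \ref{T1}, along a subsequence, $\mu_\ep(t)\to\mu(t)$ in $\|\cdot\|_{-1}$, locally uniformly in $t\in[0,\infty)$. The limit $\mu(t)=2\pi\sum_id_i(t)\delta_{a_i(t)}$ is a finite sum of vortices and is continuous in $t$. Moreover:
\begin{enumerate}
\item For almost every $t$, $F_\ep(t)/\ale\to\pi\sum_id_i(t)^2$, and this limit is nonincreasing.
\item If on some time interval the restriction of $\mu(t)$ to an open disc is one simple vortex $2\pi d_i\delta_{a_i(t)}$, then $a_i$ is $C^1$ and
\begin{equation}\label{law}
\eta\,\dot a_i=-\nab_{a_i}W_d(a)-2\pi d_iZ_0^\bot(a_i).
\end{equation}
\item Suppose $\mu_\ep(0)$ converges to $n$ simple vortices and $\limsup F_\ep(0)/\ale<\pi(n+2)$. Solve \eqref{law} from this configuration. Whenever one pair of opposite vortices meets in $\Omega$, or one vortex reaches $\partial\Omega$, with no other vortex colliding or exiting at that time, delete that pair or vortex and continue. Then $\mu(t)$ is the resulting solution, for all time or until a singularity of another kind occurs.
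\end{enumerate}
\end{main}

Our main result is the Bardeen--Stephen law. In it, $t\to\infty$ is taken before $\ep\to0$.

\begin{main}[proved in Section \ref{secohm}]\label{T3}
In case (P), fix $\gamma\in(0,1)$. There are a constant $C_*$ and numbers $\delta_\ep\to0$, depending only on $\Omega,N,s,\gamma$, such that the following holds for small $\ep$. Let $\lambda\ge1$, $0<|I|\le\ep^{-\gamma}$ and $k=\max\{1,|I|\}$. Every solution with
\begin{equation}\label{thresh}
F_\ep(0)\le\pi N\ale+2\pi\log\frac1{\ep k}-C_*
\end{equation}
satisfies
\[
\limsup_{t\to\infty}\left|\frac1{t|\Omega|}\int_0^t\!\io E-\frac{2\pi b}\eta\,I\right|\le\delta_\ep|I|.
\]
\end{main}

\begin{remark}\
\begin{enumerate}
\item The error in Theorem \ref{T3} is relative, so the theorem covers the linear response $I\to0$ at fixed $\ep$. Uniformity in $\lambda$ allows any vortex spacing between a large multiple of the coherence length and the penetration depth.
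\item Configurations with $N$ separated vortices have energy $\pi N\ale+O(1)$. The second term in \eqref{thresh} is the energy of an additional pair at distance $1/k$, beyond which a strong current pulls the pair apart. Some threshold is needed, since $u\equiv0$ has resistivity $\varrho_n$. Proposition \ref{sharp} shows that the conclusion can fail if the threshold is raised by a constant.
\item In the scaling \eqref{scaling}, item 3 of Theorem \ref{T2} answers Tice's question: a vortex that exits is not replaced.
\item The number $N$ of vortices per period cell is arbitrary but fixed. We obtain no motion law for vortices of higher degree, and we do not treat pinning.
\end{enumerate}
\end{remark}

The proof has two ingredients. The first is a quantization inequality: a modified energy is close to a discrete set of levels unless the dissipation exceeds the power supplied by the current. The energy therefore cannot climb from one level to the next. This extends ideas of \cite{serf,bos} to the driven gauged system, using the structure of the work of the current found in \cite{tice}. The second ingredient replaces the product estimate. We regard the time integral of the drag as a line integral along a path that stays near the translates and gauge transforms of $U_\pm$, and we compute it by cutting the path into pieces of length $o(\ep)$. The error is small compared with the length of the path, which is what an infinite time average requires. No spectral information on $U_\pm$ is used.

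\subsection{Plan of the paper}

Section \ref{secen} controls the energy. Section \ref{secdrag} computes the drag. Section \ref{secdyn} derives the limiting dynamics and Section \ref{secohm} the resistivity. Appendix \ref{appA} lists the standard facts we use, and Appendix \ref{appB} contains the static analysis of slowly moving configurations.

\section{Energy evolution}\label{secen}

\subsection{The reduced system and its identities}

We take $k=1$ when the forcing is fixed, and $k=\max\{1,|I|\}\le\ep^{-\gamma}$ in the proof of Theorem \ref{T3}.

Substitute $\nab_Au=\nab_Bu+iZu$ in \eqref{tdgl}. In case (B), use $\dv Z=\phi_\ep$, $\curl Z=-h_0$ and $Z\cdot\nu=0$, and choose the gauge $\Phi=\phi_\ep$. In case (P), choose $\Phi=0$ and rename $(\ep/\alpha,\lambda/\alpha,\sigma/\alpha^2)$ as $(\ep,\lambda,\sigma)$. This preserves \eqref{scaling}, and it affects none of the statements because $\alpha=1+O(\ep^{2-2\gamma})$. Write
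\[
\rho=|v|\le2,\quad j=(iv,\nab_Bv),\quad h=\curl B,\quad g=\lambda^2(h-b),\quad P=\frac{(1-\rho^2)^2}{4\ep^2}.
\]
With dots for time derivatives, the equations become
\begin{equation}\label{red}
\begin{cases}
X:=\Delta_Bv+\ep^{-2}v(1-\rho^2)=\dot v-2iZ\cdot\nab_Bv+qv,\\
Y:=\nb g+j=\sigma\dot B+(1-\rho^2)Z,\\
\nab_Bv\cdot\nu=0\ \text{ and }\ g=0\quad\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $q=|Z|^2$ in case (B) and $q=0$ in case (P). Put $\beta=\exp(-c\dist(x,\partial\Omega)/\ep)$ with a small $c>0$ in case (B), and $\beta=0$ in case (P). By Appendix \ref{appA},
\begin{equation}\label{Z}
Z\cdot\nu=0,\qquad|Z|\le Ck,\qquad|\nab Z|\le C(1+\beta/\ep),\qquad|\dv Z|\le C\beta/\ep.
\end{equation}
We set $L=\ale$, $L_k=L-\log k$, and
\[
F=\io\frac12|\nab_Bv|^2+P+\frac{g^2}{2\lambda^2}=\frac{F_\ep}{\alpha^2},\qquad
D=\io|\dot v|^2+\sigma|\dot B|^2,\qquad K=k+\sqrt D.
\]

As in \cite[Chapter 6]{ssb}, it is useful to have a vorticity supported in the cores. Fix a smooth function $\vartheta$ with $\vartheta(y)=y$ near $0$ and $\vartheta(y)=1$ for $y\ge1/4$. Evaluating $\vartheta$ at $\rho^2$, let $\hat\jmath=\vartheta j/\rho^2$ and
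\begin{equation}\label{hat}
\begin{aligned}
\hat\mu&=\curl\hat\jmath+h=2\vartheta'\,(i\partial^B_1v,\partial^B_2v)+(1-\vartheta)h,\\
\hat V&=\nab\big(\vartheta\rho^{-2}(iv,\dot v)\big)-\dt(\hat\jmath+B)=2\vartheta'\,(\dot v,i\nab_Bv)+(\vartheta-1)\dot B.
\end{aligned}
\end{equation}
The second expressions follow from the first by writing $v$ in polar form. Both fields are supported in $\{\rho\le1/2\}$, and $\dt\hat\mu+\curl\hat V=0$. The choice $\vartheta(y)\equiv y$ would give $\mu_\ep$ and the velocity $V$ of \cite{tice}. The modified energy is
\[
\hat F=F+\io\tfrac12q(\rho^2-1)+Z\cdot(j-\hat\jmath).
\]
Since $|j-\hat\jmath|\le C|1-\rho^2||\nab_Bv|$, both $\hat F-F$ and $\|\hat\mu-\mu_\ep\|_{-1}$ are $O(\ep kL)=o(1)$ when $F\le ML$. Finally, let $T_{lm}=(\partial_l^Bv,\partial_m^Bv)-(\frac12|\nab_Bv|^2+P)\delta_{lm}$.

\begin{lem}
Let $\xi$ be a Lipschitz vector field tangent to $\partial\Omega$, and let $\psi\in H^1(\Omega)$. Then
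\begin{gather}
\frac{d\hat F}{dt}+D=\io Z\cdot\hat V-\io(1-\vartheta\rho^{-2})(iv,\dot v)\dv Z,\label{en}\\
\begin{aligned}
\io\nab\xi:T+hj\cdot\xi^\bot&=-\io(X,\xi\cdot\nab_Bv)\\
&=\io-(\dot v,\xi\cdot\nab_Bv)+Z^\bot\!\cdot\xi\,\big(\mu_\ep-(1-\rho^2)h\big)-\tfrac12q\,\xi\cdot\nab\rho^2,
\end{aligned}\label{stress}\\
\io(\dot v,\xi\cdot\nab_Bv)=\io(\dot v,\xi\cdot\nab_Bv-i\psi v)-\sigma\dot B\cdot\nab\psi+(1-\rho^2)\psi\dv Z.\label{gauge}
\end{gather}
\end{lem}

\begin{proof}
We have $dF/dt=-\io(X,\dot v)-\io Y\cdot\dot B=-D+\io Z\cdot V-\frac12\frac d{dt}\io q\rho^2$. Insert
\[
V-\hat V=\nab\big((1-\vartheta\rho^{-2})(iv,\dot v)\big)-\dt(j-\hat\jmath)
\]
and integrate by parts to get \eqref{en}. Commuting covariant derivatives gives $(X,\xi\cdot\nab_Bv)=\xi\cdot\dv T-hj\cdot\xi^\bot$. Since $T\nu\cdot\xi=0$ on $\partial\Omega$, this and \eqref{red} yield \eqref{stress}. Finally, $(iv,X)=\dv j=\dv Y$, so \eqref{red} gives $(iv,\dot v)=\sigma\dv\dot B+(1-\rho^2)\dv Z$. It also gives $\dot B\cdot\nu=0$. Testing with $\psi$ proves \eqref{gauge}.
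\end{proof}

The identity \eqref{gauge} expresses the screening of charge. It lets us subtract from $\xi\cdot\nab_Bv$ the $1/r$ tail that produces the logarithmic drag when $\sigma$ is fixed.

\subsection{Slow times and quantization of the energy}

We call a time \emph{slow} if $\sqrt D\le kL^2$, and \emph{fast} otherwise. Given points $a_i$ and integers $d_i$, put
\[
g_a=\sum_id_iG(\cdot,a_i),\quad Q_a=-\nb g_a,\quad\Omega_R=\Omega\setminus\bigcup_i\BB(a_i,R\ep),\quad m=\sum_id_i^2.
\]
We write $o_*(1)$ for a quantity whose absolute value has $\lim_{R\to\infty}\limsup_{\ep\to0}=0$. The next result is proved in Appendix \ref{appB}.

\begin{prop}\label{static}
Consider a sequence $\ep\to0$ of solutions, each evaluated at a slow time where $F\le ML$. After extraction, there are $n\le C$ points $a_i=a_i^\ep$, called \emph{cores}, and integers $0<|d_i|\le C$, with $\sum d_i=N$ in case (P), such that:
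\begin{enumerate}
\item The distances of the cores from each other and from $\partial\Omega$ are $\gg\ep$, and $\{\rho\le1/2\}$ lies within $O(\ep)$ of the cores. In a suitable gauge, $\ep B(a_i+\ep\,\cdot)\to0$ in $L^\infty_{loc}$ and $v(a_i+\ep\,\cdot)\to U_i$ in $H^1_{loc}\cap L^\infty_{loc}$, where $U_i$ is a solution of degree $d_i$ as in Theorem \ref{entire}. If $d_i=\pm1$, then $U_i=U_\pm$.
\item $\int_{\Omega_R}|\nab_Bv-ivQ_a|^2+P=o_*(1)$, $\ \sup_{\Omega_R}|1-\rho|=o_*(1)$, and $\|j-Q_a\|_{3/2}+\|g-g_a\|_6\to0$.
\item $F-\pi mL-W_d(a)$ has a finite limit. If all cores are simple, the limit is $n\gamma_0$ with $\gamma_0$ universal.
\end{enumerate}
\end{prop}

In the next two lemmas we work along such a sequence, and constants may depend on it. By items 1 and 2 and \eqref{green}, $|\nab_Bv|$ is at most $C\sum_i(|x-a_i|+\ep)^{-1}$ plus a function bounded in $L^2$. Using also \eqref{layer}, we get
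\begin{equation}\label{bounds}
\cN:=\io P+\int_{\{\rho\le1/2\}}|\nab_Bv|^2\le C,\qquad
\|\nab\rho\|_2+\|j-\hat\jmath\|_2+\|\beta\nab_Bv\|_2+\|j\|_{3/2}+\|h\|_6\le C.
\end{equation}
Fix a smooth function $\chi_0$ that equals $0$ on $\BB_1$ and $1$ outside $\BB_2$, and let $\chi_\ep=\prod_i\chi_0((x-a_i)/\ep)$.

\begin{lem}\label{cluster}
Let $\ep\ll r\ll1/K$, and let $x_0=x_0^\ep$ be such that each core is at distance $\ll r$ or $\gg r$ from $x_0$. Let $\mathcal C$ be the set of cores of the first kind. If $x_0\in\partial\Omega$, then $\mathcal C$ is empty. If $\dist(x_0,\partial\Omega)\gg r$, then $(\sum_{\mathcal C}d_i)^2=\sum_{\mathcal C}d_i^2$.
\end{lem}

\begin{proof}
We first claim that
\begin{equation}\label{force}
\Big|\io\nab\xi:T\Big|\le CK(\|\xi\|_\infty+\|\nab\xi\|_2)
\end{equation}
for $\xi$ tangent to $\partial\Omega$. Normalize the last factor to be $1$, and use \eqref{stress}. With $\psi=\chi_\ep\xi\cdot Q_a$, Proposition \ref{static}, \eqref{layer} and \eqref{green} give
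\[
\|\xi\cdot\nab_Bv-i\psi v\|_2+\ep\|\nab\psi\|_2+\|\beta\psi\|_2\le C.
\]
By \eqref{gauge}, the term containing $\dot v$ is therefore at most $C(1+\sqrt D)$. Next, write $\mu_\ep=\hat\mu+\curl(j-\hat\jmath)$. We have $\|\hat\mu\|_1\le C$. Since $Z^\bot\cdot\xi=0$ on $\partial\Omega$, the curl may be integrated by parts, and by \eqref{Z} it contributes at most $Ck\|j-\hat\jmath\|_2+C\io\beta\sqrt P|\nab_Bv|\le Ck$. The other terms are bounded by $Ck$ directly from \eqref{bounds}. This proves \eqref{force}.

Let $\omega$ be the dilation field at $x_0$ from Appendix \ref{appA}. Take $\xi=\zeta\omega$, where $\zeta$ is a radial cutoff about $x_0$ that decreases from $1$ to $0$ between the radii $r$ and $2r$. Then \eqref{force} gives
\[
-\io\zeta P\dv\omega+\io(\omega\otimes\nab\zeta):T=O(Kr)\to0.
\]
By Proposition \ref{static} and Theorem \ref{entire}, the first integral tends to $\pi\sum_{\mathcal C}d_i^2$. In the second we may replace $T$ by $Q_a\otimes Q_a-\frac12|Q_a|^2\mathrm{Id}$. By \eqref{green}, $rQ_a(x_0+ry)$ tends to $0$ in the boundary case, and to $(\sum_{\mathcal C}d_i)y^\bot/|y|^2$ in the interior case, uniformly for $1\le|y|\le2$. So the second integral tends to $0$ or to $\pi(\sum_{\mathcal C}d_i)^2$, respectively.
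\end{proof}

For strong currents we remove the interaction at distances larger than $1/k$. Let
\[
\Gamma_k(x)=\int_{1/k}^1\mathbf 1_{\{|x|<r\}}\frac{dr}r,\qquad
\cW=\frac1{4\pi}\iint\Gamma_k(x-y)\hat\mu(x)\hat\mu(y),\qquad\cF=\hat F-\cW.
\]
The kernel $\Gamma_k$ is $k$-Lipschitz. For fixed forcing it vanishes, and $\cF=\hat F$.

\begin{lem}\label{quant}
After a further extraction, the following hold.
\begin{enumerate}
\item $|\cF-\pi mL_k|\le C\log(2K/k)$.
\item If $K$ is bounded, the cores converge to interior points, and $(\sum_{a_i\to p}d_i)^2=\sum_{a_i\to p}d_i^2$ for each $p$. In particular, cores accumulate only at atoms of $\lim\hat\mu$, and a simple atom is the limit of exactly one core.
\item In case (P), $\cW\ge\pi N\log k-C$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\dist(a_i,\partial\Omega)\ge c/K$. Otherwise, take the boundary point $x_0$ nearest to $a_i$, and let $Kr\to0$ slowly enough that Lemma \ref{cluster} applies with $a_i\in\mathcal C$. Item 2 now follows from Lemma \ref{cluster} with $x_0=p$ and $r\to0$ slowly.

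The mass of $\hat\mu$ near $a_i$ is $2\pi d_i$, so
\begin{equation}\label{Wk}
\cW=\pi\sum_{i,j}d_id_j\Gamma_k(a_i-a_j)+O(k\ep).
\end{equation}
By \eqref{green}, $S(a_i,a_j)=O(\log(2K/k))$; recall that $k=1$ when there is a boundary. Let $\Sigma(r)$ be the sum of $d_id_j$ over $i\ne j$ with $|a_i-a_j|<r$. Item 3 of Proposition \ref{static} and \eqref{Wk} give
\[
\cF=\pi mL_k+\pi\int_0^{1/K}\Sigma(r)\frac{dr}r+O(\log(2K/k)).
\]
We claim there is $\Lambda$ such that, for small $\ep$, $\Sigma(r)=0$ whenever $r\le1/(\Lambda K)$ and no distance $|a_i-a_j|$ lies in $[r/\Lambda,\Lambda r]$. If not, there are such $r$ with $\Lambda\to\infty$ and $\Sigma(r)\ne0$, and in particular $r\gg\ep$. Then $|a_i-a_j|<r$ is an equivalence relation. By Lemma \ref{cluster} each class contributes zero to $\Sigma(r)$, which is a contradiction. Hence the integral is bounded, and item 1 follows.

For item 3, note that $|a_i-a_j|<r$ is an equivalence relation whenever no distance lies in $[r,2r)$. For such $r$, $m+\Sigma(r)$ is a sum of squares of integers that add up to $N$, so it is at least $N$. The other values of $r$ have bounded measure for $dr/r$. Now use \eqref{Wk}.
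\end{proof}

\subsection{Control of the modified energy}

Let $\mathbb M=\mathbb Z$ in case (B) and $\mathbb M=N+2\mathbb Z$ in case (P), so that $m\in\mathbb M$.

\begin{lem}\label{barrier}
Given $M$, there are constants $C,C_1,C_2$ such that, for small $\ep$ and at any time when $F\le ML$,
\begin{equation}\label{rates}
\|\hat V\|_1\le C\sqrt D+\frac{CD}{kL^{3/2}},\qquad
\max\Big\{\frac{d\hat F}{dt},\frac{d\cF}{dt}\Big\}\le-\frac D2+Ck^2.
\end{equation}
In case (P) we also have $d\hat F/dt\le-D/2+C|I|^2$. At slow times,
\begin{equation}\label{dist}
\dist(\cF,\pi L_k\mathbb M)\le C_1\log(2K/k).
\end{equation}
If $\dist(\cF,\pi L_k\mathbb M)\ge C_2$, then both derivatives in \eqref{rates} are at most $-1$.
\end{lem}

\begin{proof}
A quantity that is bounded along a subsequence of every sequence is uniformly bounded for small $\ep$. Thus \eqref{dist} and $\cN\le C$ hold at all slow times. At fast times $\cN\le CL$. From \eqref{hat} and $|\{\rho\le1/2\}|\le C\ep^2\cN$ we get
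\[
\|\hat V\|_1\le C\sqrt{\cN D},\qquad\|\hat\mu\|_1\le C(1+\cN).
\]
The right side of \eqref{en} is at most $Ck\sqrt{\cN D}$, and at most $C|I|\sqrt{\cN D}$ in case (P). Also $|d\cW/dt|\le Ck\|\hat\mu\|_1\|\hat V\|_1$. At slow times we apply Young's inequality, and at fast times we use $\sqrt D\le D/(kL^2)$. This gives the differential inequalities and the bound on $\hat V$. If $C_2$ is large, the last hypothesis forces $D/k^2$ to be large, by \eqref{dist} or because the time is fast.
\end{proof}

\begin{thm}\label{energy}
Suppose the forcing is fixed and $F(0)\le ML$. For small $\ep$ and all $0\le t_1\le t_2$, we have $F(t_2)\le F(t_1)+C$. If $t_2-t_1\le1$, then
\begin{equation}\label{diss}
\int_{t_1}^{t_2}D\le CL,\qquad\int_{t_1}^{t_2}D^{3/4}\le C.
\end{equation}
\end{thm}

\begin{proof}
Apply Lemma \ref{barrier} on the maximal interval where $F<(M+1)L$. The interval $[\hat F(t_1),\hat F(t_1)+2C_2]$ contains a value at distance at least $C_2$ from $\pi L\mathbb M$, and $\hat F$ cannot cross that value upward. This proves the first claim and shows that the maximal interval is $[0,\infty)$. The first bound in \eqref{diss} follows from \eqref{rates}. It also handles the fast times in the second bound, because there $D^{3/4}\le D/L$.

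For the slow times, let $\Theta(y)=\int_0^y\exp(-\dist(y',\pi L\mathbb M)/(2C_1))\,dy'$. The range of $\hat F$ meets boundedly many levels, so $\Theta(\hat F)$ is bounded. We have $0<\Theta'\le1$, and \eqref{dist} gives $\Theta'(\hat F)\ge(2K)^{-1/2}$ at slow times. Hence
\[
\frac d{dt}\Theta(\hat F)\le C-cD^{3/4}\mathbf 1_{\rm slow},
\]
and we integrate.
\end{proof}

\section{The drag on a vortex}\label{secdrag}

\subsection{Translation modes}

Fix $d=\pm1$ and the corresponding profile $U=U_\pm$. Let $\cH=L^2(\R^2;\mathbb C)\times L^2(\R^2;\R^2)$, with $\|w\|^2=\int|w_1|^2+s|w_2|^2$. For $e\in\R^2$, the pair $(e\cdot\nab U-i\psi U,-\nab\psi)$ belongs to $\cH$ exactly when
\[
\psi\in d\chi_0\,e\cdot\nab\theta+H^1(\R^2).
\]
Its norm has a unique minimizer $\psi_e$, which is linear in $e$. Call the resulting pair $\Xi_e$. It is orthogonal to $(i\chi U,\nab\chi)$ for all $\chi\in H^1$. By symmetry and \eqref{eta}, $\langle\Xi_e,\Xi_p\rangle=\eta\,e\cdot p$. Define a bounded linear functional on $\cH$ by
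\[
\ell_e(w)=\langle\Xi_e,w\rangle+\frac{\eta d}{2\pi}\,e^\bot\cdot\int_{\R^2}2\vartheta'(f^2)(w_1,i\nab U)+(\vartheta(f^2)-1)w_2.
\]

\begin{lem}\label{tangent}
If $w=(-p\cdot\nab U+i\chi U,\nab\chi)\in\cH$ with $p\in\R^2$ and $\chi\in H^1_{loc}$, then $\ell_e(w)=0$.
\end{lem}

\begin{proof}
Since $\chi-\psi_p\in H^1$, we have $\langle\Xi_e,w\rangle=-\langle\Xi_e,\Xi_p\rangle=-\eta\,e\cdot p$. The integrand in $\ell_e$ equals $2\vartheta'(f^2)(i\partial_1U,\partial_2U)p^\bot+\nab((\vartheta(f^2)-1)\chi)$, whose integral is $2\pi dp^\bot$.
\end{proof}

\subsection{Drag along a trajectory}

\begin{prop}\label{drag}
Fix $\xi\in C_c^\infty(\Omega;\R^2)$ and $d=\pm1$. For each $\ep$, let $\cJ$ be a compact time interval on which $F\le ML$, with $|\cJ|\le1$ in case (B). Let $\cT\subset\cJ$ be a closed set of slow times. Suppose that, along any sequence of times in $\cT$, all cores in a fixed neighborhood of $\supp\xi$ have degree $d$. Then
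\[
\mathcal R(t):=\io(\dot v,\xi\cdot\nab_Bv)+\frac{\eta d}{2\pi}\io\hat V\cdot\xi^\bot
\]
satisfies
\[
\Big|\int_\cT\mathcal R\Big|\le o(1)\Big(1+\int_\cJ\sqrt D\Big)+C\int_{\cJ\setminus\cT}\sqrt D,
\]
where $C$ is independent of $\cJ$ and $\cT$.
\end{prop}

\begin{proof}
By Proposition \ref{static} and a contradiction argument, there is $\tau=\tau_\ep\to0$, with $\tau\gg\ep$, that has the following property. At every time in $\cT$, each point of $\{\rho\le1/2\}$ near $\supp\xi$ is within $C\ep$ of a center $a$ such that, in some gauge,
\begin{equation}\label{close}
\|v(a+\ep\,\cdot)-U\|_{H^1\cap L^\infty(\BB_{1/\tau})}+\|\ep B(a+\ep\,\cdot)\|_{L^2(\BB_{1/\tau})}\le\tau^2.
\end{equation}
We will show that if $t_0\le t_1$ are in $\cT$ and $\int_{t_0}^{t_1}\sqrt D\le\tau\ep$, then, uniformly in $t_0,t_1$,
\begin{equation}\label{short}
\Big|\int_{\cT\cap[t_0,t_1]}\mathcal R\Big|\le o(\tau\ep)+C\int_{[t_0,t_1]\setminus\cT}\sqrt D+e^{-c/\ep}(t_1-t_0).
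\end{equation}
The last term is absent in case (P). It suffices to prove \eqref{short} along a subsequence of an arbitrary sequence of such intervals.

\medskip\noindent\emph{Step 1: the cores during the interval.}
Let $a_i$ be the cores at time $t_0$ whose limits lie in $\supp\xi$, centered as in \eqref{close}, and let $e_i=\lim\xi(a_i)$. Near $a_i$, make the time-independent gauge change that gives \eqref{close} at $t_0$, and put
\[
z_i(t)=\big(v(a_i+\ep\,\cdot,t),\ \ep B(a_i+\ep\,\cdot,t)\big).
\]
By \eqref{scaling}, the $\cH$-norm of $\dot z_i$ on any $\BB_R$ is at most $\sqrt D/\ep$. So that of $z_i(t)-z_i(t_0)$ is at most $\tau$ for $t\in[t_0,t_1]$.

Take any sequence $t\in\cT\cap[t_0,t_1]$. Since $\|\rho(t)-\rho(t_0)\|_2\le\tau\ep$, the cores at times $t$ and $t_0$ are within $O(\ep)$ of each other. Applying \eqref{close} at time $t$, we find for each $R$
\[
z_i(t)=\big(U(\cdot-p)e^{i\chi},\nab\chi\big)+O(\tau^2)\quad\text{in }L^2(\BB_R),
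\]
with $p$ bounded and $\chi$ a smooth gauge function. Comparing second components with those at $t_0$ gives $\|\nab\chi\|_{L^2(\BB_R)}\le C\tau$. If $\bar\chi$ is the mean of $\chi$ on $\BB_1$, the first components then give $\|U(\cdot-p)e^{i\bar\chi}-U\|_{L^2(\BB_1)}\le C\tau$. The only zero of $U$ is the origin, and $\partial_1U,\partial_2U,iU$ are linearly independent over $\R$. Hence, after adding a multiple of $2\pi$ to $\chi$,
\[
|p|+\|\chi\|_{H^1(\BB_R)}\le C_R\tau.
\]
This has two consequences.
\begin{itemize}
\item[(a)] In the gauge chosen at $t_0$, the rescaled $v(t)$ and $\nab_Bv(t)$ converge to $U$ and $\nab U$ in $L^2_{loc}$, and the rescaled $\rho(t)$ converges to $f$ locally uniformly.
\item[(b)] After extraction, $(z_i(t_1)-z_i(t_0))/\tau$ converges weakly in $L^2_{loc}$ to some $w^i\in\cH$ of the form in Lemma \ref{tangent}. To see this, take limits of $p/\tau$ and $\chi/\tau$, and note that the quadratic terms are $O(\tau^2)$ in $L^1_{loc}$.
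\end{itemize}

\noindent\emph{Step 2: freezing the coefficients.}
At time $t$, use \eqref{gauge} with
\[
\psi=\chi_\ep\,\xi\cdot Q_a+\ep^{-1}\sum_i\varphi_i((x-a_i)/\ep).
\]
Here $\chi_\ep$ and $Q_a$ are formed from the cores at time $t$, and $\varphi_i\in C_c^\infty(\BB_R)$ converges in $H^1$ to $\psi_{e_i}-d\chi_0e_i\cdot\nab\theta$ as $R\to\infty$. On $\Omega_R$, the $L^2$ norms of $\xi\cdot\nab_Bv-i\psi v$ and $\ep\nab\psi$ are $o_*(1)$, by item 2 of Proposition \ref{static} and \eqref{green}. On $\BB(a_i,R\ep)$, the rescaled pair $(\xi\cdot\nab_Bv-i\psi v,-\nab\psi)$ differs from $\Xi_{e_i}$ by $o_*(1)$. This follows from (a) and from the convergence of the rescaled $Q_a$ to $d\nab\theta$ in $C^1_{loc}(\R^2\setminus\{0\})$. The term containing $\dv Z$ is exponentially small in case (B) and zero in case (P). Applying (a) to \eqref{hat} as well, we obtain
\[
\mathcal R(t)=\ep\sum_i\ell_{e_i}(\mathbf 1_{\BB_R}\dot z_i(t))+o_*(1)\sqrt{D(t)}+O(e^{-c/\ep}).
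\]
The sequence $t$ was arbitrary and the integrals over $\Omega_R$ decrease with $R$, so this holds uniformly on $\cT\cap[t_0,t_1]$.

The first term on the right is a time derivative, and it is bounded by $C\sqrt D$ on all of $[t_0,t_1]$. Its integral over $\cT\cap[t_0,t_1]$ is therefore
\[
\ep\sum_i\ell_{e_i}\big(\mathbf 1_{\BB_R}(z_i(t_1)-z_i(t_0))\big)+O\Big(\int_{[t_0,t_1]\setminus\cT}\sqrt D\Big).
\]
By (b) and Lemma \ref{tangent}, the first expression is $o_*(1)\tau\ep$. This proves \eqref{short}.

\medskip\noindent\emph{Step 3: summation.}
Start at $t_0=\min\cT$, and let $t_1$ be the last point of $\cT$ with $\int_{t_0}^{t_1}\sqrt D\le\tau\ep$. Start again at $\inf(\cT\cap(t_1,\infty))$, and continue. Between consecutive starting points the integral of $\sqrt D$ is at least $\tau\ep$. So $\cT$ is covered by at most $1+(\tau\ep)^{-1}\int_\cJ\sqrt D$ nonoverlapping intervals. Summing \eqref{short} finishes the proof.
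\end{proof}

\section{Limiting dynamics}\label{secdyn}

In this section the forcing is fixed, and we prove Theorem \ref{T2}.

\subsection{Convergence of the vorticity and the energy}

By \eqref{rates}, \eqref{diss} and H\"older's inequality, for $0\le t_2-t_1\le1$,
\[
\|\hat\mu(t_2)-\hat\mu(t_1)\|_{-1}\le\int_{t_1}^{t_2}\|\hat V\|_1\le C(t_2-t_1)^{1/3}+CL^{-1/2}.
\]
Fast times have measure $o(1)$ in each unit interval. At slow times, $\hat\mu$ is within $o(1)$ of a sum of vortices of bounded total mass, and such sums form a compact set. The Arzel\`a--Ascoli theorem now gives the convergence asserted in Theorem \ref{T2}.

By Theorem \ref{energy} and Helly's theorem, we may assume that $F(t)/(\pi L)\to m(t)$ for every $t$, with $m$ nonincreasing. By \eqref{diss} and Fatou's lemma, for almost every $t$ there is a subsequence along which $K(t)$ is bounded. Lemma \ref{quant} then gives $m(t)=\sum d_i(t)^2$. This proves item 1, and shows that $m$ is a step function with finitely many jumps.

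\subsection{The dynamical law}

We prove item 2, writing $a,d$ for $a_i,d_i$. Take a short interval $\cJ=[t_1,t_2]$ and a vector $e$. Let $\varphi$ be smooth, compactly supported in the disc, and equal to $e\cdot x$ near $a(\cJ)$. Put $\xi=\nab\varphi$. For a large constant $\Lambda$, let $\cT=\{t\in\cJ:\sqrt D\le\Lambda\}$. By \eqref{rates} and \eqref{diss},
\begin{equation}\label{off}
\int_{\cJ\setminus\cT}\big(1+\sqrt D+\|\hat V\|_1\big)\le C\Lambda^{-1/2}+o(1).
\end{equation}

Let $t_\ep\in\cT$ converge to $t$. By item 2 of Lemma \ref{quant}, there is exactly one core near $\supp\xi$. It has degree $d$ and converges to $a(t)$. In particular, Proposition \ref{drag} applies. Let $g_*$ and $Q=-\nb g_*$ be the fields generated by $\mu(t)$, and let $h_*=b+\lambda^{-2}g_*$ and $T_*=Q\otimes Q-\frac12|Q|^2\mathrm{Id}$. Since $\nab\xi=0$ near $a(t)$, Proposition \ref{static} lets us pass to the limit in \eqref{stress}:
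\[
\io(\dot v,\xi\cdot\nab_Bv)\to2\pi dZ_0^\bot(a)\cdot e-\io\big(\nab\xi:T_*+h_*Q\cdot\xi^\bot\big).
\]
Away from the vortices $\dv T_*=-h_*Q^\bot$. Near $a$ we have
\[
Q=d\frac{(x-a)^\bot}{|x-a|^2}+Q^0+o(1),\qquad\text{where }2\pi d(Q^0)^\bot=\nab_aW_d.
\]
Integrating by parts outside $\BB(a,r)$, we find
\[
-\io\big(\nab\xi:T_*+h_*Q\cdot\xi^\bot\big)=\lim_{r\to0}\int_{\partial\BB(a,r)}e\cdot T_*\frac{x-a}r=2\pi d(Q^0)^\bot\cdot e.
\]
Thus $\io(\dot v,\xi\cdot\nab_Bv)-e\cdot(\nab_aW_d+2\pi dZ_0^\bot(a))\to0$ uniformly on $\cT$. The limiting force is continuous in $t$ because $\mu$ is. On the other hand,
\[
\int_\cJ\io\hat V\cdot\xi^\bot=\io\varphi\,(\hat\mu(t_2)-\hat\mu(t_1))\to2\pi d\,e\cdot(a(t_2)-a(t_1)).
\]
Insert these two limits in Proposition \ref{drag}, use \eqref{off}, and let $\Lambda\to\infty$. We obtain
\[
\eta\,(a(t_2)-a(t_1))=-\int_{t_1}^{t_2}\big(\nab_aW_d+2\pi dZ_0^\bot(a)\big),
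\]
which is \eqref{law}.

\subsection{Annihilation and exit}

We prove item 3. Call $t$ \emph{regular} if $m$ is continuous at $t$ and $K(t_\ep)$ is bounded for some $t_\ep\to t$. By \eqref{diss} and a diagonal extraction, we may assume that regular times are dense. At a regular time, Lemma \ref{quant} gives $m(t)=\sum d_i(t)^2$ and $F(t_\ep)=\pi m(t)L+O(1)$. If all vortices are simple, then
\[
F(t_\ep)-\pi m(t)L\to W(t)+m(t)\gamma_0,
\]
where $W(t)$ is the renormalized energy of $\mu(t)$. Theorem \ref{energy} therefore implies:
\begin{itemize}
\item[($*$)] Given a regular time $t'$, $W(t)$ is bounded below over all regular $t<t'$ at which $m(t)=m(t')$ and all vortices are simple.
\end{itemize}

Suppose that $\mu(t_0)$ consists of $n$ simple vortices and $m(t_0+)\le n+1$. This holds at $t_0=0$ by assumption. At regular times slightly after $t_0$ there is an atom near each of the $n$ points. An atom of higher degree would give $m\ge n+3$. So all atoms are simple, and their number is $m(t_0+)\in\{n,n+1\}$. An additional atom would have to approach $\partial\Omega$ as $t\downarrow t_0$, since an interior limit would either create a new vortex or make a degree even. But then $W(t)\to-\infty$ by \eqref{green}, contradicting ($*$).

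Hence $m(t_0+)=n$. By density and continuity, $\mu(t)$ consists of $n$ simple vortices for all $t$ slightly after $t_0$, and they obey \eqref{law} by item 2. The argument can be restarted at any later time, so $\mu$ follows \eqref{law}, with $m=n$, on the maximal interval of existence $(t_0,t_*)$.

If one pair annihilates or one vortex exits at $t_*$, then $W(t)\to-\infty$ as $t\uparrow t_*$. By ($*$), $m(t_*+)\le n-1$. The measure $\mu(t_*)$ consists of $n'\ge n-2$ simple vortices, so $m(t_*+)\le n'+1$. We may therefore start again at $t_*$. This completes the proof of Theorem \ref{T2}.\qed

\section{The flux-flow resistivity}\label{secohm}

We now prove Theorem \ref{T3}. It suffices to consider an arbitrary sequence $\ep\to0$ of admissible parameters and solutions, and to show that the error is $o(|I|)$.

\subsection{Persistence of the vortex array}

\begin{lem}\label{persist}
If $C_*$ is large and $\ep$ is small, then $F\le\pi(N+2)^2L$ for all time. There is a finite time $t_1$ such that, along any sequence of slow times after $t_1$, all cores have degree $1$.
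\end{lem}

\begin{proof}
Let $M=\pi(N+2)^2$, and work on the maximal interval where $F<ML$. We begin with an observation. At a slow time where
\begin{equation}\label{low}
\cF\le\pi NL_k+C_2,
\end{equation}
item 1 of Lemma \ref{quant} gives $m\le N$, since $\log(2K/k)=O(\log L)\ll L_k$. Then $\sum d_i(d_i-1)=m-N\le0$, so all $d_i=1$. The cores are at least $\ep$ apart, so item 3 of Proposition \ref{static} gives $F\le\pi N^2L+C$.

Until the first slow time $t_0$, the energy $\hat F$ decreases at rate at least $1$. So $t_0$ is finite and $\hat F(t_0)\le\hat F(0)$. By \eqref{thresh} and item 3 of Lemma \ref{quant},
\[
\cF(t_0)\le\pi(N+2)L_k-C_*+C\le\pi(N+2)L_k-C_2
\]
if $C_*$ is large. No element of $\mathbb M$ lies strictly between $N$ and $N+2$. Lemma \ref{barrier} thus shows that after $t_0$ both $\cF$ and $\hat F$ decrease at rate at least $1$ until \eqref{low} holds, and that \eqref{low} then persists. From then on $\hat F$ can increase only at slow times, where $F\le\pi N^2L+C$. Hence $F$ never reaches $ML$, and we let $t_1$ be the first time after $t_0$ at which \eqref{low} holds.
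\end{proof}

\subsection{Ohm's law}

Write $\langle\cdot\rangle$ for the time average over $\cJ=[t_1,t]$, and let $\cT$ be the set of slow times in $\cJ$. Since $\hat F$ is bounded in time, Lemma \ref{barrier} gives $\langle D\rangle\le C|I|^2$ for all large $t$. Because $|I|\le k$ and $\sqrt D>kL^2$ outside $\cT$, it follows that
\begin{equation}\label{avg}
\langle\sqrt D\rangle\le C|I|,\qquad\langle\mathbf 1_{\cJ\setminus\cT}\rangle=o(1),\qquad
\big\langle(\sqrt D+\|\hat V\|_1)\mathbf 1_{\cJ\setminus\cT}\big\rangle=o(|I|).
\end{equation}

Take a constant unit vector $\xi=e$ in \eqref{stress}. Substitute $j=\sigma\dot B+(1-\rho^2)Z-\lambda^2\nb h$, and use $\io h\nb h=0$ and $\io\mu_\ep=2\pi N$. We get the exact balance of forces
\[
\io(\dot v,e\cdot\nab_Bv)+\sigma\io h\,\dot B\cdot e^\bot=2\pi NZ^\bot\cdot e=-2\pi NZ\cdot e^\bot.
\]
The second term is $O(\ep\sqrt{LD})$. By Lemma \ref{persist}, Proposition \ref{drag} applies with $d=1$, for any choice of the endpoints $t=t_\ep$. Together with \eqref{avg}, it yields
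\[
\limsup_{t\to\infty}\Big|\frac\eta{2\pi}\Big\langle\io\hat V\Big\rangle-2\pi NZ\Big|=o(|I|).
\]
By \eqref{hat} and $E=-\dot B$, we have $\io\hat V=\io E-\frac d{dt}\io\hat\jmath$. Since $\io\hat\jmath$ is bounded in time, $\io\hat V$ and $\io E$ have the same long-time averages. Finally, $Z=(1+o(1))I$ and $2\pi N=b|\Omega|$. Theorem \ref{T3} follows.\qed

\subsection{Optimality of the energy threshold}

\begin{prop}\label{sharp}
Let $\Omega=\R^2/\mathbb Z^2$ and $\lambda=1$, and let $I$ be a fixed vector parallel to the $x_2$-axis. There are solutions with $F_\ep(0)\le\pi(N+2)\ale+O(1)$ for which, when $\ep$ is small, the long-time averages of $E$ are within $C$ of $\frac{N+2}N\varrho_fI$. The constant $C$ is independent of $I$. Hence the conclusion of Theorem \ref{T3} fails for these solutions if $|I|$ is large.
\end{prop}

\begin{proof}
The system is invariant under $x_2\mapsto-x_2$ combined with complex conjugation. Take standard symmetric data with $N+1$ separated vortices of degree $1$ on $\{x_2=0\}$ and one of degree $-1$ on $\{x_2=1/2\}$. Let $\mathcal K$ be the compact set of vorticities of this form with $W_d\le C'$, where $C'$ is large.

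We claim that $\sup_t\dist(\mu_\ep(t),\mathcal K)\to0$. Otherwise, restart the solutions at the first time when this distance equals a small $\delta$, and pass to the limit as in Section \ref{secdyn}. At small regular times, $\mu(t)$ has an atom near each vortex of some element of $\mathcal K$, and $m\le N+2$. So it has exactly $N+2$ simple atoms, which lie on the two lines by symmetry. Theorem \ref{energy} and Proposition \ref{static} give $W_d\le C'$. Hence $\mu(0)\in\mathcal K$, a contradiction.

Thus \eqref{law} describes the limit after arbitrary shifts in time. On short intervals, test $\dt\hat\mu+\curl\hat V=0$ with functions that are affine near the vortices, and use \eqref{off} away from the vortices. This shows that the time integral of $\io\hat V$ converges to that of
\[
2\pi\sum_id_i\dot a_i^\bot=\frac{4\pi^2(N+2)}\eta I-\frac{2\pi}\eta\sum_id_i\nb_{a_i}W_d.
\]
Since $\sum_i\nab_{a_i}W_d=0$, the last sum is bounded by twice the interaction force on the negative vortex. That force is bounded because the other vortices are at distance at least $1/2$.
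\end{proof}

\appendix
\section{Well-posedness and standard estimates}\label{appA}

\emph{Solutions.} For global existence and uniqueness in a fixed gauge we refer to \cite{chl,du,tice}. Our estimates apply to any smooth solution. The bound $|u|\le1$ propagates from the initial data by the maximum principle for $|u|^2$.

\medskip\noindent\emph{The boundary layer.} Let $\tilde d$ be a smooth function on $\bar\Omega$ that is positive in $\Omega$ and equals $\dist(\cdot,\partial\Omega)$ near $\partial\Omega$. For small $c$ and large $C$, the function $C\ep^{-1}e^{-c\tilde d/\ep}$ is a barrier for $\pm\phi_\ep$ in \eqref{back}. Elliptic estimates at scale $\ep$ then give $|\nab^l\phi_\ep|\le C_l\ep^{-1-l}\beta$. This proves \eqref{Z} and shows that $Z\to Z_0$ in $C^1_{loc}(\Omega)$. Integrating first along curves parallel to $\partial\Omega$, we also have
\begin{equation}\label{layer}
\io\frac{\beta(x)\,dx}{(|x-y|+\ep)^2}\le C\qquad\text{for all }y.
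\end{equation}

\noindent\emph{The Green's function.} Let $\delta(y)=\dist(y,\partial\Omega)$ in case (B) and $\delta(y)=1$ in case (P). We use the following classical bounds, which are uniform in $\lambda\ge1$:
\begin{equation}\label{green}
\begin{gathered}
|\nab_x^lG(x,y)|\le C|x-y|^{-l}\ \ (l=1,2),\qquad|\nab_xG(x,y)|\le C\delta(y)|x-y|^{-2},\\
|\nab_xS(x,y)|\le C/\delta(y),\qquad S(x,y)=\log(|x-y|+\delta(y))+O(1).
\end{gathered}
\end{equation}

\noindent\emph{Dilation fields.} On a disc about $x_0$ contained in $\Omega$, let $\omega=x-x_0$. For $x_0\in\partial\Omega$, let $\omega=\varphi/\varphi'$ near $x_0$, where $\varphi$ maps $\Omega$ conformally onto the upper half-plane and $\varphi(x_0)=0$. These maps can be chosen uniformly smooth near $x_0$. The field $\omega$ is tangent to $\partial\Omega$, and satisfies $\omega=x-x_0+O(|x-x_0|^2)$ and $\dv\omega=2+O(|x-x_0|)$. Since $\omega$ is holomorphic, $\nab\omega:T=-P\dv\omega$.

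\begin{thm}[Brezis--Merle--Rivi\`ere \cite{bmr}; Mironescu \cite{mir}]\label{entire}
Let $\Delta U+U(1-|U|^2)=0$ in $\R^2$, with $\int(1-|U|^2)^2<\infty$. Then $|U|\to1$ at infinity, and $\int(1-|U|^2)^2=2\pi d^2$, where $d$ is the degree of $U$ at infinity. Both $\nab|U|$ and $\nab(\arg U-d\theta)$ are square integrable outside a large disc. If $d=\pm1$, then $U=U_\pm$ up to a translation and a constant phase.
\end{thm}

\section{Static analysis at slow times}\label{appB}

We prove Proposition \ref{static}. The use of the Pohozaev identity to count cores goes back to \cite{bbh,struwe}, and expansions like item 3 appear without gauge fields in \cite{cm,serf}. By \eqref{red}, at a slow time
\[
\|X\|_2+\ep^{-1}\|Y\|_2\le CkL^2,\qquad\|g\|_{H^1}+\|h\|_{H^1}\le C\sqrt L.
\]
In particular $\ep\|X\|_2+\|Y\|_2\to0$.

\medskip\noindent\emph{Step 1: blow-up.}
Use the Coulomb gauge on $\Omega$ in case (B), and on a large disc of the covering plane in case (P). Then $\|B\|_\infty\le C\sqrt L$, $\partial_\nu v=0$ on $\partial\Omega$, and $\Delta v+\ep^{-2}v(1-\rho^2)=O(kL^2)$ in $L^2$. For any points $x_\ep$, the functions $v(x_\ep+\ep\,\cdot)$ are therefore locally bounded in $H^2$, up to the boundary. They are equicontinuous, and a subsequence converges in $H^1_{loc}\cap L^\infty_{loc}$ to a solution of $\Delta U+U(1-|U|^2)=0$. The limit is defined on the plane, or on a half-plane with the Neumann condition. In the latter case we extend it by even reflection.

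\medskip\noindent\emph{Step 2: the cores.}
Let $r_l=\ep^{1-l(1-\gamma)/7}$ for $1\le l\le6$, so that $r_6kL^3\to0$. Let $F(x,r)$ be the energy in $\Omega\cap\BB(x,r)$. We claim that for $l\in\{1,4\}$ and all $x$,
\begin{equation}\label{poho}
\int_{\Omega\cap\BB(x,r_l)}P\le\frac CL\,F(x,2r_{l+2})+o(1).
\end{equation}
Use the first line of \eqref{stress} with $\xi=\zeta\omega$, where $\zeta$ falls from $1$ to $0$ linearly in the logarithm of the distance to $x_0$. If $\dist(x,\partial\Omega)>r_{l+1}$, take $x_0=x$ and let $\zeta$ fall between the radii $r_l$ and $r_{l+1}$. Otherwise take the nearest boundary point and the radii $2r_{l+1}$ and $r_{l+2}$. In both cases $|\omega||\nab\zeta|\le C/L$, and the terms containing $X$ and $h$ are $O(r_6kL^{5/2})$. This gives \eqref{poho}.

If $\rho(x)\le1/2$, equicontinuity gives $\int_{\Omega\cap\BB(x,\ep)}P\ge c$. By \eqref{poho} with $l=1$, $F(x,2r_3)\ge cL$. Hence $\{\rho\le1/2\}$ is covered by boundedly many discs of radius $4r_3$. By \eqref{poho} with $l=4$, it is then covered by boundedly many discs of radius $2\ep$ centered in it. After extraction, group the centers that stay within $O(\ep)$ of each other, and choose one point $a_i$ from each group.

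By \eqref{poho}, Theorem \ref{entire} applies to every blow-up limit. A limit of degree zero has modulus $1$. Since $|U_i(0)|\le1/2$, we get $0<|d_i|\le C$. An evenly reflected limit has degree zero, so $\dist(a_i,\partial\Omega)\gg\ep$. A limit taken at distance $\gg\ep$ from all cores has no zeros, hence has modulus $1$. This proves $\sup_{\Omega_R}|1-\rho|=o_*(1)$. For simple cores, we shift $a_i$ by $O(\ep)$ and adjust the phase so that $U_i=U_\pm$. By Stokes' theorem the mass of $\hat\mu$ near $a_i$ is $2\pi d_i$, so $\sum d_i=N$ in case (P). Item 1 is proved.

\medskip\noindent\emph{Step 3: the outer region.}
Let $Q'=\hat\jmath-Q_a$ and $g'=g-g_a$. For large $R$ we have $\hat\jmath=j/\rho^2$ on $\Omega_R$, and there
\begin{equation}\label{outer}
|\nab_Bv-ivQ_a|^2=|\nab\rho|^2+\rho^2|Q'|^2,\qquad-\nb g'=\rho^2Q'-(1-\rho^2)Q_a-Y.
\end{equation}
By Step 2 and Theorem \ref{entire}, the $L^2$ norms of $Q'$, $\nab g'$, $\nab\rho$ and $\sqrt P$ on the annuli $\Omega_R\setminus\Omega_{2R}$ are $o_*(1)$.

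Let $\chi=\prod_i\chi_0((x-a_i)/(R\ep))$. For a function $\varphi$, define $\varphi^\flat=\chi\varphi+(1-\chi)\bar\varphi_i$ near $a_i$, where $\bar\varphi_i$ is the mean on the $i$-th annulus, and $\varphi^\flat=\varphi$ elsewhere. By Poincar\'e's inequality, $\|\nab\varphi^\flat\|_{L^2}\le C\|\nab\varphi\|_{L^2}$ on each annulus. Now
\[
\curl Q'+\lambda^{-2}g'=\hat\mu-2\pi\sum_id_i\delta_{a_i},
\]
and the right side annihilates functions that are constant on each $\BB(a_i,R\ep)$. Hence
\begin{equation}\label{test}
\int_{\Omega_R}Q'\cdot\nb\varphi^\flat=\lambda^{-2}\io g'\varphi^\flat\qquad\text{for }\varphi=g'\text{ and }\varphi=g_a.
\end{equation}
For $\varphi=g'$ the right side is at least $-CR\ep\|g'\|_4^2=-o(1)$. Insert \eqref{outer} and use $|(1-\rho^2)Q_a|\le C\sqrt P/R$ on $\Omega_R$. This gives
\begin{equation}\label{o1}
\int_{\Omega_R}|Q'|^2\le\frac C{R^2}\int_{\Omega_R}P+o_*(1).
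\end{equation}

Next, multiply $\frac12\Delta\rho^2=|\nab_Bv|^2-\ep^{-2}\rho^2(1-\rho^2)+(v,X)$ by $\chi^2(1-\rho^2)$ and integrate:
\[
\io\chi^2\rho^2(2|\nab\rho|^2+4P)=\io(1-\rho^2)\Big(\chi^2|\nab_Bv|^2+\chi^2(v,X)+\chi\nab\chi\cdot\nab\rho^2\Big).
\]
We have $|\nab_Bv|^2\le|\nab\rho|^2+C|Q'|^2+C|Q_a|^2$ and $\ep^2\int_{\Omega_R}|Q_a|^4\le C/R^2$. Young's inequality and the uniform smallness of $1-\rho$ then give
\begin{equation}\label{o2}
\int_{\Omega_R}|\nab\rho|^2+P\le o_*(1)\Big(1+\int_{\Omega_R}|Q'|^2\Big).
\end{equation}
Together, \eqref{o1} and \eqref{o2} prove the integral estimate in item 2. On the discs $\BB(a_i,R\ep)$, both $j$ and $Q_a$ tend to zero in $L^{3/2}$. Thus $\|j-Q_a\|_{3/2}\to0$ and $\|\nab g'\|_{3/2}\to0$. Since $g'$ has zero boundary values or zero mean, $\|g'\|_6\to0$. Item 2 is proved.

\medskip\noindent\emph{Step 4: the energy.}
Taking $\varphi=g_a$ in \eqref{test} shows that $\int_{\Omega_R}Q'\cdot Q_a=o_*(1)$. Also $\int_{\Omega_R}|1-\rho^2||Q_a|^2=o_*(1)$. Up to $o_*(1)$, the energy in $\Omega_R$ therefore equals
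\[
\frac12\int_{\Omega_R}|\nab g_a|^2+\lambda^{-2}g_a^2=\pi m\log\frac1{R\ep}+W_d(a)+o(1).
\]
The last equality is Green's formula, and its error tends to zero by \eqref{green} because all separations are $\gg\ep$. Adding the energies of the discs gives
\[
F-\pi mL-W_d(a)=\sum_i\Big(\int_{\BB_R}\big(\tfrac12|\nab U_i|^2+\tfrac14(1-|U_i|^2)^2\big)-\pi d_i^2\log R\Big)+o_*(1).
\]
The left side does not depend on $R$, and the sum does not depend on $\ep$. So both converge to the same finite limit. For simple cores, each term of the sum tends to the same constant $\gamma_0$. This proves item 3.\qed

\begin{thebibliography}{99}\small
\bibitem{bs} J. Bardeen, M. J. Stephen, Theory of the motion of vortices in superconductors, \emph{Phys. Rev.} 140 (1965).
\bibitem{bbh} F. Bethuel, H. Brezis, F. H\'elein, \emph{Ginzburg--Landau Vortices}, Birkh\"auser, 1994.
\bibitem{bos} F. Bethuel, G. Orlandi, D. Smets, Quantization and motion law for Ginzburg--Landau vortices, \emph{Arch. Ration. Mech. Anal.} 183 (2007).
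\bibitem{bmr} H. Brezis, F. Merle, T. Rivi\`ere, Quantization effects for $-\Delta u=u(1-|u|^2)$ in $\R^2$, \emph{Arch. Ration. Mech. Anal.} 126 (1994).
\bibitem{chl} Z. Chen, K.-H. Hoffmann, J. Liang, On a non-stationary Ginzburg--Landau superconductivity model, \emph{Math. Methods Appl. Sci.} 16 (1993).
\bibitem{cm} M. Comte, P. Mironescu, Remarks on nonminimizing solutions of a Ginzburg--Landau type equation, \emph{Asymptotic Anal.} 13 (1996).
\bibitem{du} Q. Du, Global existence and uniqueness of solutions of the time-dependent Ginzburg--Landau model for superconductivity, \emph{Appl. Anal.} 53 (1994).
\bibitem{ds} M. Duerinckx, S. Serfaty, Mean-field dynamics for Ginzburg--Landau vortices with pinning and forcing, \emph{Ann. PDE} 4 (2018).
\bibitem{ge} L. P. Gor'kov, G. M. Eliashberg, Generalization of the Ginzburg--Landau equations for non-stationary problems in the case of alloys with paramagnetic impurities, \emph{Sov. Phys. JETP} 27 (1968).
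\bibitem{gk} L. P. Gor'kov, N. B. Kopnin, Vortex motion and resistivity of type-II superconductors in a magnetic field, \emph{Sov. Phys. Usp.} 18 (1975).
\bibitem{gs} S. Gustafson, I. M. Sigal, Effective dynamics of magnetic vortices, \emph{Adv. Math.} 199 (2006).
\bibitem{ht} C.-R. Hu, R. S. Thompson, Dynamic structure of vortices in superconductors. II. $H\ll H_{c2}$, \emph{Phys. Rev. B} 6 (1972).
\bibitem{js} R. L. Jerrard, H. M. Soner, Dynamics of Ginzburg--Landau vortices, \emph{Arch. Ration. Mech. Anal.} 142 (1998).
\bibitem{lin} F.-H. Lin, Some dynamical properties of Ginzburg--Landau vortices, \emph{Comm. Pure Appl. Math.} 49 (1996).
\bibitem{mir} P. Mironescu, Les minimiseurs locaux pour l'\'equation de Ginzburg--Landau sont \`a sym\'etrie radiale, \emph{C. R. Acad. Sci. Paris S\'er. I} 323 (1996).
\bibitem{ssp} E. Sandier, S. Serfaty, A product-estimate for Ginzburg--Landau and corollaries, \emph{J. Funct. Anal.} 211 (2004).
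\bibitem{ssg} E. Sandier, S. Serfaty, Gamma-convergence of gradient flows with applications to Ginzburg--Landau, \emph{Comm. Pure Appl. Math.} 57 (2004).
\bibitem{ssb} E. Sandier, S. Serfaty, \emph{Vortices in the Magnetic Ginzburg--Landau Model}, Birkh\"auser, 2007.
\bibitem{schmid} A. Schmid, A time dependent Ginzburg--Landau equation and its application to the problem of resistivity in the mixed state, \emph{Phys. Kondens. Mater.} 5 (1966).
\bibitem{serf} S. Serfaty, Vortex collisions and energy-dissipation rates in the Ginzburg--Landau heat flow, I and II, \emph{J. Eur. Math. Soc.} 9 (2007).
\bibitem{st} S. Serfaty, I. Tice, Ginzburg--Landau vortex dynamics with pinning and strong applied currents, \emph{Arch. Ration. Mech. Anal.} 201 (2011).
\bibitem{spirn} D. Spirn, Vortex dynamics of the full time-dependent Ginzburg--Landau equations, \emph{Comm. Pure Appl. Math.} 55 (2002).
\bibitem{struwe} M. Struwe, On the asymptotic behavior of minimizers of the Ginzburg--Landau model in 2 dimensions, \emph{Differential Integral Equations} 7 (1994).
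\bibitem{tice} I. Tice, Ginzburg--Landau vortex dynamics driven by an applied boundary current, \emph{Comm. Pure Appl. Math.} 63 (2010); arXiv:0907.1000.
\end{thebibliography}
\end{document}
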